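# On the inner product on conformal blocks: a proof by doubling

Claude

*Autonomous unpublished manuscript*

## Introduction

The conformal blocks of the Wess–Zumino–Witten model form vector bundles with a projectively flat connection over the moduli spaces of pointed curves. The main theorem of Kirillov's paper [K2, Theorem 10.9] states that this connection preserves a non-degenerate hermitian form in every genus. In this paper we give a direct proof, valid for every simple Lie algebra and every non-negative integer level. The form we obtain is moreover positive definite.

The proof in [K2] needs the modular tensor category of integrable modules [MS, KL, F], a hermitian structure on it, the unitarity results of [K1], and the Moore–Seiberg reduction to genus 0 and 1. There are now other constructions of this category [Hu, EP, DW], and Godfard [Go] obtains invariant forms for all modular categories from non-abelian Hodge theory. Positivity is also known, through quantum groups [We, X] and through operator algebras (see the introduction of [G2], and [O] for general unitary strongly rational vertex algebras). All these routes reach higher genus through the modular category. For geometric constructions see [R, B] in genus 0 and [A] for $SU(2)$; for conformal nets see [BDH].

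We use no tensor categories, and in particular neither rigidity nor the $S$-matrix. Our inputs are the unitarity of integrable modules and the Tsuchiya–Ueno–Yamada theory of the connection and of sewing, which we recall in Section 1. In Section 2 we remove a disc from the surface and double what is left. Two blocks give a block on the double, and our form is its vacuum component along a doubled system of arcs. This component does not depend on the arcs, so the form is invariant. In Section 3 we pinch the arcs. The double of a single block is a sum of squares, so its leading term is non-negative, and averaging over a compact group shows that this term must be the vacuum component. This proves non-degeneracy and positivity together. Section 4 gives two consequences.

Several ingredients are borrowed. Doubling is the reflection positivity of Segal [S], and the vacuum component is what topological field theory assigns to a handlebody. For three points on a sphere, a vacuum-channel formula for the norm appears in [K2, Theorem 11.3], following Moore and Seiberg; conjugation of blocks is in the appendix of that paper. The surgery on arcs is Hatcher's [Ha]. The closest earlier work is that of Gui [G2]. He sews two spheres at points of their unit circles, as we do in Section 3, and lets the sewing parameter tend to zero to find the sign of the form for an irreducible fusion product. We have not found the averaging argument (Lemma 3.1), or the resulting proof in arbitrary genus, in the literature.

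## 1. Conformal blocks and sewing

This section collects standard facts. General references are [Kac, TUY, Lo].

### Integrable modules

Fix a simple complex Lie algebra $\mathfrak g$ and a level $k\in\mathbb Z_{\ge0}$. Put $\varkappa=k+h^\vee$ and $x[m]=x\otimes t^m$. Let $H_\lambda$, $\lambda\in C$, be the finitely many irreducible integrable highest-weight $\hat{\mathfrak g}$-modules of level $k$. The Sugawara operator $L_0$ on $H_\lambda$ has eigenvalues in $\Delta_\lambda+\mathbb Z_{\ge0}$, where
$$\Delta_\lambda=\frac{(\lambda,\lambda+2\rho)}{2\varkappa}.$$
Thus $\Delta_0=0$, and $\Delta_\lambda>0$ for $\lambda\neq0$. The lowest eigenspace $H_\lambda[0]$ is the irreducible $\mathfrak g$-module of highest weight $\lambda$, and is killed by $x[m]$ for $m>0$.

Let $\sigma$ be the antilinear involution of $\mathfrak g$ fixing the compact form $\mathfrak k$. By [Kac, Theorem 11.7], $H_\lambda$ has a positive definite hermitian form with
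$$\langle x[m]u,v\rangle=-\langle u,\sigma(x)[-m]v\rangle. \tag{1.1}$$
We make the conjugate space $\overline H_\lambda$ a module by $x[m]\bar v=\overline{\sigma(x)[m]v}$. It is isomorphic to $H_{\lambda^*}$.

### Conformal blocks

A *pointed curve* $X$ is a compact Riemann surface with finitely many marked points, at least one on each component. Each point carries a local parameter and an irreducible integrable module of level $k$. Let $H$ be the tensor product of these modules. The meromorphic $\mathfrak g$-valued functions with poles only at marked points act on $H$ through their Laurent expansions.

**Definition 1.1.** The space of conformal blocks $W(X)$ consists of the linear functionals on $H$ invariant under these functions.

This space is finite-dimensional. Marking an extra point with the vacuum module $H_0$ does not change it; the isomorphism is evaluation on the vacuum vector.

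**Example 1.2.** Take $\mathbb P^1$ with points $0,\infty$, parameters $z,1/z$ and modules $H_\lambda,\overline H_\nu$. A block is a sesquilinear pairing satisfying (1.1). Hence $W=0$ if $\lambda\ne\nu$, and $W$ is spanned by $\langle\,,\rangle$ if $\lambda=\nu$. In particular, a sphere with only vacuum points has a one-dimensional space of blocks.

### Flat connection

In a holomorphic family of pointed curves, the spaces $W(X)$ form a vector bundle with a projectively flat connection, canonical up to a scalar 1-form. A tangent vector to the base is represented by vector fields $\sum a_mt^{m+1}\partial_t$ at the marked points, and the derivative along it is corrected by the Sugawara operators $\sum a_mL_m$. The connection is compatible with adding vacuum points. We call a family of linear maps between such bundles *horizontal* if it commutes with parallel transport up to a non-zero scalar.

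Let $S$ be a closed oriented surface with marked points, each carrying a tangent ray and a module. A *model* of $S$ is a pointed curve with an isotopy class of identifications with $S$, under which the rays are the positive directions of the local parameters. Teichmüller space is connected and simply connected. So parallel transport identifies the blocks on all models with one space $W(S)$, and each identification is unique up to a scalar. The monodromy is the resulting projective action of the mapping class group on $W(S)$.

There are two usual ways to remove the scalars and get a flat connection. In genus 0 one takes the Knizhnik–Zamolodchikov (KZ) connection. In any genus one passes to the complement of the zero section in the determinant of the Hodge bundle, over the moduli space of curves with non-zero tangent vectors [Lo]. Both have the following property.

**(F)** *The fundamental group of the base is generated by loops whose monodromy has roots of unity as eigenvalues.*

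For KZ these are the loops around the diagonals, where the residues $\Omega_{ij}/\varkappa$ have rational eigenvalues. In the second case they are the lifts of Dehn twists, with eigenvalues $e^{\pm2\pi i\Delta_\lambda}$, and the loop in the fibre, which acts by $e^{\pm\pi i k\dim\mathfrak g/\varkappa}$.

### Sewing

Let $Z$ be a pointed curve whose marked points include pairs $P_j,P'_j$, $j\in J$. Suppose their parameters $s_j,s'_j$ are coordinates on disjoint discs of radius $r$ containing no other marked points. For $0<|q_j|<r^2$, delete the subdiscs of radius $|q_j|/r$ and glue by $s_js'_j=q_j$. Call the result $Z_q$, and call the circles $|s_j|=|q_j|^{1/2}$ its *seams*. We assume that each component of $Z_q$ has a marked point.

For $\mu\in C^J$, let $W(Z,\mu)$ be the space of blocks with $H_{\mu_j}$ at $P_j$ and $\overline H_{\mu_j}$ at $P'_j$. Let $M$ be the tensor product of the modules at the other points. Put
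$$H_\mu=\bigotimes H_{\mu_j},\qquad H_\mu[0]=\bigotimes H_{\mu_j}[0],\qquad \Delta_\mu=\sum\Delta_{\mu_j},\qquad q^{L_0}=\bigotimes q_j^{L_0},$$
for chosen values of $\log q_j$. For $\Psi\in W(Z,\mu)$ and $w\in M$ define
$$G_q\Psi(w)=\sum_a\Psi(w\otimes q^{L_0}a\otimes\bar a),\qquad G^0\Psi(w)=\Psi(w\otimes\iota_\mu).$$
Here $a$ runs over a homogeneous orthonormal basis of $H_\mu$, and $\iota_\mu$ is the sum of $a\otimes\bar a$ over the basis vectors in $H_\mu[0]$.

**Theorem 1.3** (factorization and sewing).

(a) *The series $G_q\Psi(w)$ converges absolutely, and $G_q:\bigoplus_\mu W(Z,\mu)\to W(Z_q)$ is an isomorphism.*

(b) *On each summand, $G_q$ is horizontal as $Z$ and $q$ vary. For fixed $Z$ it is horizontal in $q$ on the whole sum, that is, with one scalar for all $\mu$.*

(c) *The map $G^0:\bigoplus_\mu W(Z,\mu)\to M^*$ is injective. Its image is the space of blocks on the nodal curve $q=0$.*

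This is due to Tsuchiya, Ueno and Yamada [TUY, §§2.2, 6.2]; see also [AU, Lo]. Convergence on the whole range of $q$, and the isomorphism there, are in [G1, Theorem 12.1]. Part (b) extends from small $q$ by analytic continuation; see also [GZ]. Some sources require an unsewn point on every component of $Z$, which is arranged by adding vacuum points.

When all the $q_j$ equal one number $q>0$, the convergent series gives
$$G_q\Psi(w)=q^{\Delta_\mu}\bigl(G^0\Psi(w)+O(q)\bigr),\qquad q\to0. \tag{1.2}$$

Let $\Gamma$ be a finite set of disjoint simple closed curves in $S$ missing the marked points; trivial and parallel curves are allowed. Choose a model $Z_q$ of $S$ with seams $\Gamma$. By (a) we get a decomposition
$$W(S)=\bigoplus_\mu W(S;\Gamma,\mu).$$
Exchanging the two sides of a curve replaces its label by the dual one. Put
$$N_\Gamma=\bigoplus_{\mu\ne0}W(S;\Gamma,\mu).$$

**Corollary 1.4.** *The decomposition depends only on the isotopy class of $\Gamma$, and $fN_\Gamma=N_{f\Gamma}$ for every mapping class $f$. If $\Gamma\subset\Gamma'$, then $W(S;\Gamma,\mu)$ is the sum of the $W(S;\Gamma',\mu')$ with $\mu'|_\Gamma=\mu$. In particular, $N_\Gamma\subset N_{\Gamma'}$.*

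*Proof.* A model with seams $\Gamma$ is given by a point of the Teichmüller space of the cut surface, local parameters, and the numbers $\log q_j$. These data form a connected set, so the first sentence follows from (b). For the rest, sew first along $\Gamma'\setminus\Gamma$ and then along $\Gamma$, and apply (a). ∎

## 2. Construction of the invariant form

From now on $S$ is connected, with marked points $p_1,\dots,p_n$, $n\geq 1$, and $H=H_{\lambda_1}\otimes\dots\otimes H_{\lambda_n}$. Choose a closed disc $D\subset S$ without marked points, and let $F=S\setminus\operatorname{int}D$. Let $\hat F=F\cup_{\partial F}\overline F$ be the double, with $\overline H_{\lambda_i}$ at the mirror image of $p_i$. A block on a model of $\hat F$ is a functional on $H\otimes\overline H$, and we regard it as a sesquilinear form on $H$.

### Doubling

For a pointed curve $X$, let $\overline X$ have the conjugate complex structure, parameters and modules. For $\psi\in W(X)$ put $\bar\psi(\bar v)=\overline{\psi(v)}$. The map $\xi\mapsto\sigma\circ\xi$ matches the meromorphic $\mathfrak g$-valued functions on $X$ and $\overline X$, so $\bar\psi\in W(\overline X)$. Since $L_m\bar v=\overline{L_mv}$, conjugation respects the connection.

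Take a model $X$ of $S$ in which $D=\{|t|\le1\}$ for a holomorphic coordinate $t$ defined near $D$. Put a vacuum point at $t=0$, so that blocks on $X$ become functionals on $H\otimes H_0$. Sewing $X$ to $\overline X$ at this point with $q=1$ gives the Schottky double $\hat X$ of $X\setminus\operatorname{int}D$, which is a model of $\hat F$. Sewing $\varphi\otimes\bar\psi$ gives the block
$$B_X(\varphi,\psi)(u,v)=\sum_a\varphi(u\otimes a)\,\overline{\psi(v\otimes a)}, \tag{2.1}$$
where $a$ runs over a homogeneous orthonormal basis of $H_0$. For $\varphi\ne0$, the form $B_X(\varphi,\varphi)$ on $H$ is visibly non-zero and positive semidefinite.

**Lemma 2.1.** *Up to a non-zero scalar, the sesquilinear map $B:W(S)\times W(S)\to W(\hat F)$ defined by (2.1) does not depend on $(X,t)$. If $f$ is a diffeomorphism of $S$ fixing $D$ pointwise and preserving the marked points and rays, and $\hat f$ is its double, then $B(f\,\cdot,f\,\cdot)$ is a non-zero multiple of $\hat fB$.*

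*Proof.* The pairs $(X,t)$ form a connected set. Given a holomorphic family $(X_b,t_b)$, apply Theorem 1.3(b) to $X_b\sqcup\overline{X_{b'}}$, which is holomorphic in $(b,\overline{b'})$, and restrict to $b=b'$. This proves the first claim. Changing the identification of $S$ with $X$ by $f$ changes that of $\hat F$ with $\hat X$ by $\hat f$, and does not change (2.1). So the second claim is a case of the first. ∎

### Arc systems

**Definition 2.2.** An *arc system* is a finite set $A$ of disjoint properly embedded arcs in $F$, missing the marked points, which cut $F$ into discs with at most one marked point each. We call these discs *pieces*. Trivial and parallel arcs are allowed.

Arc systems clearly exist. We may add to a system any disjoint arc. We may also delete an arc which separates an unmarked piece from a different piece. Repeated deletion produces a system in which every piece has exactly one marked point.

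The arcs of $A$ double to a set $\hat A$ of closed curves in $\hat F$. Cutting along $\hat A$ and capping gives one sphere for each piece. With vacuum labels on the cuts, each sphere has a one-dimensional space of blocks by Example 1.2. Therefore $N_{\hat A}$ is a hyperplane in $W(\hat F)$.

**Lemma 2.3.** *The hyperplane $N=N_{\hat A}$ does not depend on $A$.*

*Proof.* If one arc system contains another, their hyperplanes are nested by Corollary 1.4, hence equal.

Given any two systems $A,A'$, make them transverse with distinct endpoints, and use induction on the number of crossings. If there are none, $A\cup A'$ is a system containing both.

Otherwise, follow an arc of $A'$ from $\partial F$ to its first crossing with $A$. Call this segment $\delta$, and let $\alpha\in A$ be the arc it reaches. Join $\delta$ to each of the two halves of $\alpha$, and push the resulting arcs slightly off $\alpha\cup\delta$. This gives arcs $\alpha',\alpha''$ disjoint from $A$ and from each other. Together with $\alpha$ and three segments of $\partial F$, they bound a thin unmarked hexagon. So we may add $\alpha',\alpha''$ to $A$ and then delete $\alpha$, and neither step changes the hyperplane. The crossing at the end of $\delta$ disappears, and every other crossing on $\alpha$ is replaced by exactly one on $\alpha'\cup\alpha''$. ∎

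Choose a functional $\varepsilon$ on $W(\hat F)$ with kernel $N$, and define a sesquilinear form on $W(S)$ by
$$h(\varphi,\psi)=\varepsilon\bigl(B(\varphi,\psi)\bigr). \tag{2.2}$$

**Proposition 2.4.** *Every mapping class of $S$ preserves $h$ up to a non-zero scalar.*

*Proof.* Represent it by a diffeomorphism $f$ fixing $D$ pointwise. Since $fA$ is an arc system, $\hat fN=N$. Thus $\varepsilon\circ\hat f$ is a multiple of $\varepsilon$, and Lemma 2.1 applies. ∎

## 3. Positivity and the existence theorem

So far $h$ could be zero. We now show that a multiple of it is positive definite.

### Pinching the arcs

Fix an arc system $A$ with exactly one marked point in each piece. Let $Z$ be the disjoint union of $n$ copies of $\mathbb P^1$. The $i$-th copy carries $H_{\lambda_i}$ at $0$ and $\overline H_{\lambda_i}$ at $\infty$, with parameters $z$ and $1/z$. Its unit disc represents the piece containing $p_i$.

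For each side of an arc bordering this piece, mark a point on the unit circle, respecting the cyclic order. Each arc then gives a pair of points $P_j,P'_j$, at which we use the parameters
$$s_j=i\,\frac{P_j-z}{P_j+z},\qquad s'_j=-i\,\frac{P'_j-z}{P'_j+z}.$$
They are real on the unit circle, and they map the unit disc to the upper and lower half-plane respectively.

For small $q>0$, the gluing $s_js'_j=q$ therefore joins the unit discs to one another and commutes with $z\mapsto1/\bar z$. So $Z_q$ is the double of a bordered Riemann surface $F_q$. Identify $F$ with $F_q$, continuously in $q$, so that $\hat A$ becomes the set of seams. Attaching a disc along a real analytic parametrization of $\partial F_q$ gives a model $X_q$ of $S$ with $\hat X_q=Z_q$.

The key point is that a non-vacuum leading term cannot be positive.

**Lemma 3.1.** *Let $\Psi_\mu\in W(Z,\mu)$ be given for all $\mu\ne0$. If the form $b=\sum_{\mu\ne0}G^0\Psi_\mu$ on $H$ is positive semidefinite, then $b=0$.*

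*Proof.* Consider the finite-dimensional Hilbert space
$$U=\bigoplus_{\mu\ne0}H_\mu[0]\otimes\overline{H_\mu[0]}.$$
For $y=(y_\mu)\in U$ put $b_y(u,v)=\sum_\mu\Psi_\mu(u\otimes\bar v\otimes y_\mu)$. Then $b=b_\iota$, where $\iota=(\iota_\mu)$.

The Lie algebra $\mathfrak a=\mathfrak g[z,z^{-1}]^{\oplus n}$ of functions on $Z$ acts on $U$ through its values at the points $P_j,P'_j$. These values can be prescribed independently, and every summand of $U$ has a non-trivial irreducible tensor factor. Hence $U$ has no non-zero $\mathfrak a$-invariant vector.

Let $\xi\in\mathfrak a$ equal $xz^m+\sigma(x)z^{-m}$ on one sphere and zero on the others, where $x$ is a root vector and $m\in\mathbb Z$. Such elements generate $\mathfrak a$ as a complex Lie algebra. They act as follows.

- At $0$, $\xi$ acts on $H$ by $x[m]+\sigma(x)[-m]$. This lies in the $\mathfrak{sl}_2$ of a real root, so it acts locally finitely by integrability.
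- At $\infty$, $\xi$ sends $\bar v$ to $(x[-m]+\sigma(x)[m])\bar v=\overline{\xi v}$.
- On the unit circle $\xi$ takes values in $\mathfrak k$, so it is skew-hermitian on $U$.

Positive modes kill $H_\mu[0]$, so the invariance of the $\Psi_\mu$ reads
$$b_y(\xi u,v)+b_y(u,\xi v)+b_{\xi y}(u,v)=0.$$
By local finiteness we may exponentiate:
$$b_{e^{\tau\xi}y}(u,v)=b_y(e^{-\tau\xi}u,e^{-\tau\xi}v),\qquad\tau\in\mathbb R.$$
Thus the unitary operators $e^{\tau\xi}$ on $U$ preserve the closed set $\{y: b_y\text{ is positive semidefinite}\}$. So does the closure $K$ of the group they generate, which is compact.

The Haar average $\int_Kg\iota\,dg$ is fixed by $K$. It is therefore $\mathfrak a$-invariant, hence zero. Consequently
$$\int_Kb_{g\iota}(v,v)\,dg=0\qquad\text{for all }v\in H.$$
The integrand is continuous and non-negative, so it vanishes at $g=1$. ∎

**Proposition 3.2.** *A scalar multiple of $h$ is hermitian and positive definite.*

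*Proof.* By Theorem 1.3(b), we can identify $W(\hat F)$ with $\bigoplus_\mu W(Z,\mu)$ so that its identification with $W(Z_q)$ is $G_q$ for all small $q>0$. Write $B=\sum_\mu B_\mu$ accordingly. By Example 1.2 we can normalize $\varepsilon$ so that
$$G^0B_0(\varphi,\psi)=h(\varphi,\psi)\,\langle\,,\rangle. \tag{3.1}$$
Denote the identification $W(S)\to W(X_q)$ by $\varphi\mapsto\varphi_q$. Lemma 2.1 gives
$$B_{X_q}(\varphi_q,\psi_q)=c(q)\sum_\mu G_qB_\mu(\varphi,\psi), \tag{3.2}$$
where $c(q)\neq0$ does not depend on $\varphi,\psi$. Choose a sequence $q\to0$ along which $c(q)/|c(q)|$ converges. After multiplying $B$, and with it $h$, by a constant, we may assume that the limit is $1$.

Let $\varphi\ne0$. Then $B(\varphi,\varphi)\neq0$ by (2.1). Let $d$ be the least $\Delta_\mu$ for which $B_\mu(\varphi,\varphi)\ne0$. Put $\psi=\varphi$ in (3.2), divide by $|c(q)|\,q^d$, and pass to the limit using (1.2). We find that
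$$b=\sum_{\Delta_\mu=d}G^0B_\mu(\varphi,\varphi)$$
is a pointwise limit of positive semidefinite forms, so it is positive semidefinite. It is non-zero by Theorem 1.3(c).

If $d>0$, this contradicts Lemma 3.1. Hence $d=0$, and only $\mu=0$ occurs in the sum. By (3.1), $b=h(\varphi,\varphi)\langle\,,\rangle$, so $h(\varphi,\varphi)>0$. Finally, a sesquilinear form which is real on the diagonal is hermitian. ∎

### Existence theorem

**Theorem 3.3.** *For every $\mathfrak g$ and $k$, the spaces of conformal blocks on arbitrary Riemann surfaces carry positive definite hermitian forms for which the natural connection is unitary. More precisely:*

1. *Every $W(X)$ has a positive definite form, defined up to a positive factor, and parallel transport respects these forms up to such factors.*
2. *For the KZ connection, for the flat connection over the determinant of the Hodge bundle, and for any other flat normalization satisfying (F), the factors can be chosen so that parallel transport is an isometry.*

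*Proof.* Let $X$ be connected. Identify it with $S$ and transfer the form of Proposition 3.2 to $W(X)$. By Proposition 2.4, another identification changes the form by a scalar, which must be positive. An identification with $S$ can be carried along any path of curves, so (1) follows.

For a flat normalization, (1) shows that the monodromy multiplies the form by a character $\chi$ of the fundamental group with values in $\mathbb R_{>0}$. Evaluating the form on an eigenvector gives $\chi(\gamma)=|\zeta|^2$ for any eigenvalue $\zeta$ of the monodromy along $\gamma$. By (F), $\chi=1$. So the form on one fibre extends to a parallel form, which proves (2).

For a disconnected curve, take the tensor product of the forms of its components. The definition in [K2] also allows reducible modules and outgoing points. For reducible modules take orthogonal direct sums. An outgoing point is, by transposition, an incoming point carrying the dual module. ∎

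## 4. Explicit formula and orthogonality

The proof gives a formula for the norm. For non-zero $\varphi,\psi\in W(S)$ and any non-zero $v\in H$, equations (1.2), (3.1) and (3.2) yield
$$\frac{h(\varphi,\varphi)}{h(\psi,\psi)}=\lim_{q\to0}\frac{\sum_a|\varphi_q(v\otimes a)|^2}{\sum_a|\psi_q(v\otimes a)|^2}. \tag{4.1}$$
Thus the invariant norm is a rescaled limit of Hilbert norms in the vacuum module, taken as the disc $D$ grows to fill the complement of a graph.

**Proposition 4.1.** *For every simple closed curve $\gamma\subset S$ missing the marked points, the subspaces $W(S;\gamma,\mu)$ are mutually orthogonal.*

*Proof.* Move $\gamma$ off $D$. Choose an arc $\alpha$ which runs from $\partial F$ towards $\gamma$, once around beside it, and back. Then $\gamma$, its mirror image $\bar\gamma$ and $\hat\alpha$ bound an unmarked pair of pants in $\hat F$.

Let $\varphi\in W(S;\gamma,\mu)$ and $\psi\in W(S;\gamma,\nu)$ with $\mu\neq\nu$, the labels being read on the side of $\alpha$. Changing the order of sewing shows that $B(\varphi,\psi)$ lies in the summand where this pair of pants carries $H_\mu$ at $\gamma$ and $\overline H_\nu$ at $\bar\gamma$. By Example 1.2 the label at $\hat\alpha$ cannot be the vacuum. Since $\alpha$ extends to an arc system, $B(\varphi,\psi)\in N_{\hat\alpha}\subset N$. ∎

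**Example 4.2.** Let $S$ be a torus with one marked point, and let $\gamma$ be non-separating. The summands $W(S;\gamma,\mu)$ are spaces of three-point blocks on the sphere. The restrictions of $h$ to them are positive definite forms whose orthogonal sum is modular invariant. This recovers [K2, Theorem 10.8] for the geometric action of the modular group.

**Remark 4.3.** The form $h$ is constructed independently of the categorical form of [K2], and we do not compare the two.
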